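# Real quadratic singular moduli and ideal class groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Gross–Kohnen–Zagier theorem, and its converse, with values in the ideal class groups of class fields of totally real fields. For coprime fundamental discriminants we then prove the Darmon–Vonk conjecture on real quadratic singular moduli in an integral form. We also compute the residues of these numbers at inert primes and show that they generate class fields.

## 1. Introduction

The difference $j(\tau_1)-j(\tau_2)$ of two singular moduli lies in a compositum of ring class fields, and its factorization is governed by the formula of Gross and Zagier [GZ]. Such a formula exhibits a principal ideal, hence a relation in a class group. Moreover, the residue of the difference at a supersingular prime depends only on data in a quaternion algebra. This article proves counterparts of these facts for real quadratic fields.

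Let $D_1,D_2>1$ be coprime fundamental discriminants. Put $K_i=\mathbb Q(\sqrt{D_i})$ and $D=D_1D_2$, and let $p$ be an odd prime inert in both fields. We assume that at least one $K_i$ has no unit of norm $-1$. Equivalently, the compositum $H$ of their narrow Hilbert class fields is a CM field. Let $c$ be its complex conjugation.

Let $\tau,\omega$ be RM points of discriminants $D_1,D_2$. Darmon and Vonk [DV] attach $p$-adic numbers to them by evaluating rigid meromorphic cocycles. We use the formulation of Sprehe [Sp]. For $\mathrm T$ in an ideal $\mathcal I_p$ of the Hecke algebra, the class $\mathrm T\mathcal D_\omega$ is the divisor of a rigid meromorphic cocycle $\mathcal J^{\mathrm T}_\omega$ for $\Gamma=\mathrm{SL}_2(\mathbb Z[1/p])$. Its value
$$J_p^{\mathrm T}(\tau,\omega)=\mathcal J_\omega^{\mathrm T}[\tau]\in\mathbb C_p^\times$$
is well defined modulo the group $E_\tau$ of all roots of units of $K_1$. Darmon and Vonk conjecture that such values lie in $H$, obey a reciprocity law, and have factorizations of Gross–Zagier type [DV, §3].

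The conjecture has two layers. Call a divisor $Z$ of $H$ *odd* if $cZ=-Z$. It is then the divisor of a unique $u(Z)\in H^\times\otimes\mathbb Q$ with $u(Z)^{1+c}=1$. The rational layer asserts that $J_p^{\mathrm T}=u(Z_{\mathrm T})$ for an explicit divisor $Z_{\mathrm T}$. This only places a power of $J_p^{\mathrm T}$ in $H$, with exponent controlled by the class number of $H$. The integral layer asserts that $Z_{\mathrm T}$ is principal. The two are related as the Gross–Stark and Brumer–Stark conjectures are.

Our central result explains the integral layer over any totally real field $F$. Let $L/F$ be an unramified totally real quadratic extension. In Section 2 we attach to it a class field $H$, assumed to be CM, and odd divisors $Z(x)$. They are supported on the *inert primes* of $H$, meaning those above primes of $F$ that are inert in $L$.

**Theorem A [Theorem 3.1].** *Let $\ell\nmid 2d_F$ be a prime, and let $\lambda$ be a $\mathbb Z/\ell^n$-valued function on the inert primes of $H$ with $\lambda(c\mathfrak L)=-\lambda(\mathfrak L)$. Then $\lambda$ comes from a character of the class group of $H$ if and only if all the series*
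$$\sum_{\nu\gg0}\lambda(Z(\nu x))\,\mathbf q^\nu$$
*are Katz Hilbert cusp forms of weight one and level one.*

Thus relations in the class group correspond to linear relations among Fourier coefficients. Taking $L=K_1K_2$ and $F=\mathbb Q(\sqrt D)$, and adding a $p$-adic argument, we obtain both layers.

**Theorem B [Theorems 4.2 and 5.1].** *For $\mathrm T\in\mathcal I_p$, the element $u_{\mathrm T}=u(Z_{\mathrm T})$ lies in $H^\times\otimes\mathbb Z[1/6pD]$, obeys the Shimura reciprocity law, and satisfies*
$$J_p^{\mathrm T}(\tau,\omega)=u_{\mathrm T}\qquad\text{in }\mathbb C_p^\times/E_\tau E_\omega .$$

Let $q\ne p$ be inert in $K_1$ and $K_2$. To a prime $\mathfrak Q\mid q$ of $H$ we attach an explicit theta series $\Theta_{\mathfrak Q}\in S_2(\Gamma_0(pq))$. It replaces the pair of supersingular reductions.

**Theorem C [Theorem 4.2].** *For almost all $q$, the norm of $u_{\mathrm T}\bmod\mathfrak Q$ in $\mathbb F_q^\times\otimes\mathbb Z[1/6pD]$ is, up to a power independent of $q$, an explicit combination of Fourier coefficients of a tame derivative of $\Theta_{\mathfrak Q}$.*

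**Corollary D [Corollary 5.5].** *For suitable $\mathrm T\in\mathcal I_p$, every element of $H$ that represents a non-zero power of $J_p^{\mathrm T}(\tau,\omega)$ generates $H$ over $K_1K_2$.*

We do not prove integrality at the primes dividing $6pD$, and we do not treat non-maximal orders. Our multiplicities are signed counts of ideals. We do not translate them into the intersection numbers of [DV, Conjecture 3.27]; for that dictionary see [Ri, DJ].

The plan of attacking the rational layer by $p$-adic deformation of theta series of $L/F$ is due to Darmon and Vonk; see the survey [FLPSW]. Such deformations were used for the Dedekind–Rademacher cocycle in [DPV] and for CM points in [Da]. Their Fourier coefficients were studied in [DLR, Be]. The use of auxiliary primes to remove an ambiguity by units comes from Dasgupta and Kakde [DK]. The divisors $Z(x)$ are modelled on those of [KRY, HY].

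Theorem A is a first-order modularity lifting theorem with torsion coefficients, of the kind proved over $\mathbb Q$ in [CG]. We prove it by deforming a theta series at one auxiliary inert prime. The obstruction is a derived Hecke operator in the sense of [HV], and it vanishes for a parity reason; compare [DHRV]. Theorem C is an analogue of de Shalit's theorem on differences of supersingular invariants [dS].

Section 2 constructs the divisors and Section 3 proves Theorem A. Section 4 applies it to RM points. Section 5 compares $u_{\mathrm T}$ with $J_p^{\mathrm T}$, using Sprehe's antisymmetry theorem in the last step.

## Preliminaries and notations

*General notations.* We fix embeddings $\mathbb C\hookleftarrow\overline{\mathbb Q}\hookrightarrow\mathbb C_p$. The idele class group of a number field $M$ is $C_M$. Reciprocity maps send uniformizers to arithmetic Frobenius elements. We write $R[\epsilon]=R[X]/(X^2)$.

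*Hilbert modular forms.* Let $F$ be totally real, with ring of integers $O_F$, different $\mathfrak d$ and discriminant $d_F$. Let $\ell\nmid d_F$. For a fractional ideal $\mathfrak c$ put
$$\Gamma_{\mathfrak c}=\mathrm{SL}_2(F)\cap\begin{pmatrix}O_F&\mathfrak c\mathfrak d^{-1}\\ \mathfrak c^{-1}\mathfrak d&O_F\end{pmatrix}.$$
Let $S(\mathfrak c,R)$ be the module of Katz cusp forms of parallel weight one for $\Gamma_{\mathfrak c}$ over a $\mathbb Z_\ell$-algebra $R$. We identify forms with their expansions $\sum a_\nu\mathbf q^\nu$, where $0\ll\nu\in\mathfrak c^{-1}$.

Let $\mathcal O$ be the ring of integers of a large finite extension of the completion of $\mathbb Q_\ell^{\rm ur}$. Let $\mathcal K\subset \mathrm{GL}_2(\mathbb A_{F,f})$ be the maximal compact subgroup attached to the above order with $\mathfrak c=O_F$. For neat $\mathcal K'\subset\mathcal K$ that is maximal at $\ell$, let $H^i(\mathcal K',R)$ be the cohomology of the sheaf of weight one cusp forms on a toroidal compactification over an $\mathcal O$-algebra $R$. Put $\mathcal S(R)=\varinjlim H^0(\mathcal K',R)$. We use the following known facts.

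**(F1)** [Di] A form $h\in\mathcal S(R)$ is determined by its coefficients $a(y,h)$, which depend on the finite part of an idele $y$. Its classical components are $h_y=\sum a(\nu y,h)\mathbf q^\nu$. Right translation away from $\ell$ is normalized by $a(y,\mathrm{diag}(d,1)h)=a(yd,h)$.

We say that $h$ has *type* $\vartheta$ if $\mathcal K$ acts on it by $\vartheta\circ\det$. A function on ideles that transforms by $\vartheta$ under units is the coefficient function of such a form exactly when all $h_y$ lie in $S((y),R)$.

At primes where $h$ is spherical up to twist, including those above $\ell$, there are commuting Hecke and diamond operators with
$$a(y,T(\varpi)h)=a(y\varpi,h)+a(y/\varpi,\langle\varpi\rangle h)\qquad(y\text{ integral}).$$
They commute with translations at the other primes.

**(F2)** [Di, ERX] The modules $H^i(\mathcal K',\mathcal O)$ are finitely generated, and Hecke operators away from $\ell$ act on the long exact sequences for change of coefficients. Suppose $\mathcal K'$ is maximal at $\mathfrak q\nmid\ell\mathfrak d$, and let $\mathcal K''=\ker(\mathcal K'\to\mathrm{PGL}_2(\mathbb F_{\mathfrak q}))$. The corresponding covering has inertia groups of order prime to $\ell$. So Hochschild–Serre gives an equivariant injection
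$$H^1(\mathrm{PGL}_2(\mathbb F_{\mathfrak q}),H^0(\mathcal K'',R))\hookrightarrow H^1(\mathcal K',R).$$

**(F3)** [Ha, Su] Over $\mathbb C$, the part of $H^i(\mathcal K',\mathbb C)$ with the Hecke eigenvalues of a cuspidal representation $\Pi$ is the relative Lie algebra cohomology of $\Pi^{\mathcal K'}$.

**(F4)** Let $R$ be local, and finite free over $\mathcal O/\ell^N$. Let $h\in\mathcal S(R)$ have $a(1,h)=1$ and be a spherical eigenform outside an ideal $\mathfrak n$ prime to $\ell$. Assume that its residual representation is absolutely irreducible. Then there is $\rho_h:G_F\to\mathrm{GL}_2(R)$, unramified outside $\mathfrak n$, *also above $\ell$*, whose Frobenius traces and determinants are the eigenvalues of $T(\varpi)$ and $\langle\varpi\rangle$.

This is the main theorem of [DDW] and its corollary. To reach the $\Gamma_1$-level used there, cut the coefficients down to $y$ near $1$ at $\mathfrak n$ by unipotent averaging, and then sum over $\mathrm{diag}(d,1)$.

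Suppose also that $h$ is fixed by the pro-unipotent Iwahori subgroup at $\mathfrak q\nmid\ell$, and that $w\in W_{F_{\mathfrak q}}$ maps to a uniformizer $\varpi$. Then
$$a(y\varpi^2,h)-\operatorname{tr}\rho_h(w)\,a(y\varpi,h)+\det\rho_h(w)\,a(y,h)=0\qquad(y\text{ integral}).\tag{1.1}$$
This is local–global compatibility [Ca, Ta] in large weight, where $h$ lifts after multiplication by a power of the Hasse invariant.

## 2. Special divisors

Let $L/F$ be a quadratic extension of totally real fields, unramified at all primes. Write $*$ for its involution, $\mathrm{Nm}$ for its norm and $\chi$ for its character. If $z\in L\otimes\mathbb R$ and $\mathrm{Nm}\,z\gg0$, the two components of $z$ above a real place of $F$ have a common sign. Let $\operatorname{sgn}z$ be the product of these signs. Then $\operatorname{sgn}(z/z^*)$ is the sign of $\mathrm N_{L/\mathbb Q}z$.

Let $G$ be the group of ideals of $L$, modulo ideals of $F$ and principal ideals $(z)$ with $\mathrm N_{L/\mathbb Q}z>0$. Let $H/L$ be its class field. The class $c$ of an element of negative norm is complex conjugation at every real place. **We assume $c\neq1$**, so that $H$ is CM. The group $\mathrm{Gal}(H/F)$ is generalized dihedral, and primes inert in $L/F$ split completely in $H/L$.

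### 2.1. Definition of the divisors

Let $W$ be the relative Weil group of $L/F$. It contains $C_L$ with index two. Its abelianization $\mathrm{ab}:W\to C_F$ is $\mathrm{Nm}$ on $C_L$, and $w^2=\mathrm{ab}(w)$ for $w\notin C_L$.

Consider the pairs $(w,y)\in W\times\mathbb A_F^\times$ with $y_\infty\gg0$ and $\mathrm{ab}(w)=y$ in $C_F$. Let $\mathcal W$ be the quotient of this group by the pairs $(z,\mathrm{Nm}\,z)$ with $z\in\widehat O_L^\times\times L_\infty^\times$ and $\operatorname{sgn}z_\infty=1$. The *degree* of $x=(w,y)$ is the ideal $(y)$. We call $x$ *coherent* if $w\in C_L$, that is, if $\chi(\deg x)=1$, and *incoherent* otherwise.

Three kinds of elements occur below.

- A totally positive $\nu\in F$ gives the central element $\nu=(1,\nu)$.
- An ideal $\mathfrak b$ of $L$ generated by a finite idele $z$ gives $[\mathfrak b]=(z,\mathrm{Nm}\,z)$.
- An inert prime $\mathfrak L\mid\mathfrak l$ of $H$ gives $[\mathfrak L]=(w_{\mathfrak L},\varpi_{\mathfrak l})$. Here $w_{\mathfrak L}$ lies in a local Weil group above $\mathfrak L$ and maps to the uniformizer $\varpi_{\mathfrak l}\in F_{\mathfrak l}^\times$.

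**Lemma 2.1.** *(1) The map $\mathfrak b\mapsto[\mathfrak b/\mathfrak b^*]$ identifies $G$ with the kernel of $\deg$. If $\mathrm{Nm}\,z\gg0$, then $[(z)]$ equals $\mathrm{Nm}\,z$ or $c\,\mathrm{Nm}\,z$, according as $\operatorname{sgn}z=1$ or $-1$.*

*(2) For $\sigma\in G$ we have $[\sigma\mathfrak L]=\sigma[\mathfrak L]=[\mathfrak L]\sigma^{-1}$ and $[\mathfrak L]^2=[\mathfrak lO_L]$.*

*Proof.* Every coherent element has the form $\nu[\mathfrak a]$. It is trivial exactly when $\mathfrak a=(z)$ with $\nu\,\mathrm{Nm}\,z=1$ and $\operatorname{sgn}z=1$. If its degree is trivial, then $\nu$ is a norm by Hasse's theorem. So we may assume $\nu=1$, and then $\mathfrak a=\mathfrak b/\mathfrak b^*$. Now (1) follows from Hilbert 90, because $*$-invariant ideals come from $F$.

Conjugation by $z\in C_L$ multiplies $w_{\mathfrak L}$ by $z/z^*$ and moves $\mathfrak L$ by the Artin symbol of $z$. This shows that $[\mathfrak L]$ is well defined. Together with $w_{\mathfrak L}^2=\varpi_{\mathfrak l}$ it gives (2). ∎

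For coherent $x$, count integral ideals of $L$ with signs:
$$r(x)=\#\{\mathfrak b:[\mathfrak b]=x\}-\#\{\mathfrak b:[\mathfrak b]=cx\},\qquad\theta_x=\sum_{\nu\gg0}r(\nu x)\mathbf q^\nu .$$
For incoherent $x$, define
$$Z(x)=\sum_{\mathfrak l\text{ inert}}\ \sum_{\mathfrak L\mid\mathfrak l}\frac{1+\operatorname{ord}_{\mathfrak l}\deg x}{2}\;r(x[\mathfrak L]^{-1})\cdot\mathfrak L .$$
A term vanishes unless $\operatorname{ord}_{\mathfrak l}\deg x$ is odd and positive. So $Z(x)$ is an odd divisor with integer coefficients. By Lemma 2.1,
$$\sigma Z(x)=Z(\sigma x)\qquad(\sigma\in G).\tag{2.1}$$

### 2.2. Theta series

Let $\phi$ be an odd character of $G$, so that $\phi(c)=-1$. By Tate's lifting theorem there is a finite order character $\psi$ of $C_L$ with $\psi(z/z^*)=\phi(z)$. On $\widehat O_L^\times$ it has the form $\vartheta\circ\mathrm{Nm}$. After twisting by a character of $C_F$, we may assume that $\psi$ is unramified at any given finite set of primes.

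The representation $\rho=\mathrm{Ind}\,\psi$ is totally odd, and absolutely irreducible modulo every odd prime. We write it so that $\rho|_{C_L}=\mathrm{diag}(\psi,\psi^*)$. The automorphic induction $\Pi$ of $\psi$ contains a unique normalized holomorphic form $f$ of weight one and type $\vartheta$. Its coefficients are $a(y)=\sum_z\psi(z)$, where $z$ runs over the integral finite ideles of norm $y$ modulo units of norm one.

If $x=(w,y)$ and $(z,y)=\sigma x$, then $\psi(z)=\phi(\sigma)\psi(w)$. Hence
$$a(y)=\frac{\psi(w)}2\sum_{\sigma\in G}\phi(\sigma)r(\sigma x),\qquad r(x)=\frac2{|G|}\sum_{\phi\text{ odd}}\psi(w)^{-1}a(y).\tag{2.2}$$
In particular, $\theta_x$ is a weight one cusp form for $\Gamma_{\deg x}$. The first formula also defines $f$ when $\psi$ has values in any ring $R$ in which $2$ is invertible.

### 2.3. First-order deformations

Let $\tilde\rho=(1+\epsilon\kappa)\rho$ be a deformation of $\rho$ to $R[\epsilon]$ with the same determinant, and let $b$ be the $\epsilon$-part of its trace. Since $\rho$ is scalar on $G_H$, the cocycle $\kappa$ restricts to an additive character of $C_H$ with values in $\mathrm M_2(R)$. For $w\in W\setminus C_L$ put
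$$\lambda_w=(\rho(w)\kappa)_{11}:C_H\to R .$$
This character is odd. The Cayley–Hamilton identity for $\tilde\rho(w_{\mathfrak L})$ gives $\kappa(w_{\mathfrak L}^2)=b(w_{\mathfrak L})\rho(w_{\mathfrak L})^{-1}$. Viewing $\varpi_{\mathfrak l}$ in $H_{\mathfrak L}^\times$, we get
$$\lambda_w(\varpi_{\mathfrak l})=\psi(ww_{\mathfrak L}^{-1})\,b(w_{\mathfrak L}).\tag{2.3}$$
This holds for every uniformizer, also where $\tilde\rho$ is ramified.

**Lemma 2.2.** *Fix uniformizers $\varpi_{\mathfrak l}$ and elements $b_{\mathfrak l}\in R$ for the inert $\mathfrak l$. Put $\lambda_w(\mathfrak L)=\psi(ww_{\mathfrak L}^{-1})b_{\mathfrak l}$ and*
$$B(y)=\sum_{\mathfrak l\text{ inert}}\frac{1+\operatorname{ord}_{\mathfrak l}y}{2}\,b_{\mathfrak l}\,a(y/\varpi_{\mathfrak l}).$$

*(1) The function $a+\epsilon B$ is the normalized solution of the Hecke recursions with central character $\det\rho$, eigenvalue $\epsilon b_{\mathfrak l}$ at inert primes, and eigenvalue $a(\varpi_{\mathfrak l})$ at split primes.*

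*(2) If $x=(w,y)$ is incoherent, then $B(y)=\frac12\lambda_w(Z(x))$. If $\chi(y)=1$, then $B(y)=0$.*

*Proof.* At an inert prime the local solution takes the value $\psi(\varpi)^k$ at $\varpi^{2k}$, and the value $\epsilon(k+1)b_{\mathfrak l}\psi(\varpi)^k$ at $\varpi^{2k+1}$. This gives (1). By (2.2) and Lemma 2.1,
$$a(y/\varpi_{\mathfrak l})=\tfrac12\sum_{\mathfrak L\mid\mathfrak l}\psi(ww_{\mathfrak L}^{-1})\,r(x[\mathfrak L]^{-1}).$$
This gives (2), since $a$ is supported on $\chi=1$. ∎

## 3. The modularity theorem

**Theorem 3.1.** *Let $\ell\nmid2d_F$, and let $\lambda$ be an odd $\mathbb Z/\ell^n$-valued function on the inert primes of $H$. The following are equivalent.*

1. *$\lambda$ is induced by a homomorphism $\mathrm{Cl}(H)\to\mathbb Z/\ell^n$.*
2. *For all incoherent $x$, the series $\sum_\nu\lambda(Z(\nu x))\mathbf q^\nu$ lies in $S(\deg x,\mathbb Z/\ell^n)$.*

### 3.1. Tame deformations

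Let $\mathfrak q$ be inert, let $\ell^N>1$ divide $|\mathbb F_{\mathfrak q}^\times|$, and let $\delta:\mathbb F_{\mathfrak q}^\times\to R=\mathcal O/\ell^N$ be a homomorphism. For $\mathfrak Q\mid\mathfrak q$ in $H$, let $\delta_{\mathfrak Q}$ be the composition of $\delta$ with the norm from the residue field of $\mathfrak Q$.

Consider the pairs $(\varphi,s)$ with $s\in R$, $\varphi:\mathbb F_{\mathfrak q}^2\setminus\{0\}\to R$ and $\varphi(dv)=\varphi(v)+s\delta(d)$. Let $\mathcal E_\delta$ be the module of these pairs modulo constant functions. It is an extension of $\mathrm{PGL}_2(\mathbb F_{\mathfrak q})$-modules
$$0\to\mathrm{St}\to\mathcal E_\delta\xrightarrow{\ s\ }R\to0,$$
a tame version of Breuil's extension of the Steinberg representation [Br].

Let $e_0\in\mathrm{St}$ be the indicator function of the row vectors with $v_1\neq0$. Let $e_1$ have $s=1$, and take the value $\delta(v_1)$ if $v_1\ne0$ and $\delta(v_2)$ otherwise. Then
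$$\begin{pmatrix}d_1&*\\0&d_2\end{pmatrix}e_1=e_1+\delta(d_1/d_2)\,e_0 .\tag{3.1}$$
On classical forms we let $\gamma$ act by $h\mapsto h|\gamma^{-1}$.

**Proposition 3.2.** *Fix an incoherent $x$ of degree $\mathfrak c$ and a finite set $Y\subset\mathfrak c^{-1}$ of totally positive elements. There is a positive multiple $t$ of the class number of $H$ with the following property. For almost all inert $\mathfrak q$, all $\mathfrak Q\mid\mathfrak q$, and all $\ell^N$ and $\delta$ as above with $\ell\nmid 2d_F$, there is an $\mathrm{SL}_2(\mathbb F_{\mathfrak q})$-equivariant map $\Phi$ from $\mathcal E_\delta$ to the weight one cusp forms for $\Gamma_{\mathfrak c}(\mathfrak q)$ over $R$, such that*
$$\Phi(e_0)=t\,\theta_{x[\mathfrak Q]^{-1}},\qquad a_\nu(\Phi(e_1))=-\delta_{\mathfrak Q}\big(u(Z(\nu x))^t\big)\quad(\nu\in Y).$$

*Proof.* Fix $\ell$. For each odd $\phi$, choose $\psi$ and a neat normal subgroup $\mathcal K'\subset\mathcal K$ fixing $f$. We arrange that both are unramified outside an ideal $\mathfrak f$ prime to $\ell$ and to $\nu\mathfrak c$ for $\nu\in Y$.

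A *constant* will mean a non-zero element of $\mathcal O$ independent of $\mathfrak q,N,\delta$. The same choices serve for almost all $\ell$. The constants below then come from finitely generated modules over one ring of $S$-integers, so they are units for almost all $\ell$. It therefore suffices to treat our fixed $\ell$.

*Step 1: the obstruction vanishes.* Let $Vf=\mathrm{diag}(\varpi_{\mathfrak q}^{-1},1)f$. This form is Iwahori-fixed, and its trace to level $\mathcal K'$ vanishes because $a(\varpi_{\mathfrak q})=0$. So $e_0\mapsto Vf$ defines an equivariant map $\mathrm{St}\to H^0(\mathcal K'',R)$. By (F2), the obstruction to extending it to $\mathcal E_\delta$ is a class $\mathrm{ob}\in H^1(\mathcal K',R)$.

This class has type $\vartheta$ and the Hecke eigenvalues of $f$ away from $\ell\mathfrak f\mathfrak q$. Let $\chi$ also denote multiplication by the locally constant function $\chi\circ\det$. We have $\chi f=f$, and $\chi Vf=-Vf$ because $\mathfrak q$ is inert. Thus $\chi\,\mathrm{ob}=-\mathrm{ob}$.

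In characteristic zero no non-zero class has these properties. Indeed, $\chi$ preserves $\Pi$, and it commutes with $\mathcal K$ and with $\mathrm{GL}_2(F\otimes\mathbb R)$ because $L$ is totally real. The type $\vartheta$ part of $\Pi$ is the irreducible representation $\Pi_\infty$. So $\chi$ acts on it by a scalar, which is $1$ because $\chi f=f$. Now apply (F3).

Finitely many of our linear conditions therefore define an injective map from $H^1(\mathcal K',\mathcal O)[1/\ell]$ to a power of itself. This map has an integral left inverse up to a constant. The sequence
$$0\to H^1(\mathcal K',\mathcal O)/\ell^N\to H^1(\mathcal K',R)\to H^2(\mathcal K',\mathcal O)[\ell^N]\to0$$
now shows that a constant kills $\mathrm{ob}$, for almost all $\mathfrak q$. We obtain a map $\Phi_\phi:\mathcal E_\delta\to H^0(\mathcal K'',R)$ that sends $e_0$ to a constant multiple of $Vf$.

*Step 2: an eigenform.* By multiplicity one there is an operator $\mathrm{pr}$, the product of $\sum_{k\in\mathcal K/\mathcal K'}\vartheta(\det k)^{-1}k$ with a polynomial in finitely many Hecke operators, that is a constant multiple of the projector onto $f$. Multiply it by the exponent of the torsion of $H^1(\mathcal K',\mathcal O)$. Then $\mathrm{pr}\,H^0(\mathcal K',R)\subset Rf$ for all $N$.

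Let $X$ be a Hecke operator at a prime not dividing $\mathfrak f\mathfrak q$, or a diamond operator, and let $X_f$ be its eigenvalue on $f$. The map $(X-X_f)\Phi_\phi$ kills $\mathrm{St}$, so it has values in $H^0(\mathcal K',R)$. Hence $(X-X_f)\,\mathrm{pr}\,\Phi_\phi(e_1)\in Rf$.

Replace $\Phi_\phi$ by $\frac12(1-\chi)\,\mathrm{pr}\,\Phi_\phi$, and write $\Phi_\phi(e_0)=tVf$ and $g=\Phi_\phi(e_1)$. The operator $\chi$ anticommutes with Hecke operators at inert primes and commutes with the other $X$. So $f+\epsilon g$ is a normalized eigenform outside $\mathfrak f\mathfrak q$, with eigenvalues as in Lemma 2.2.

By (F4) it has a Galois representation $\tilde\rho$ as in §2.3, unramified outside $\mathfrak f\mathfrak q$. The local units above $\mathfrak f$ have finite $\ell$-part. After multiplying $\Phi_\phi$ by a constant, $\lambda_w$ is therefore unramified outside $\mathfrak q$. Write $x=(w,y)$ with $y_{\mathfrak q}=1$. Then (2.3) and Lemma 2.2 give
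$$a(\nu y,g)=\tfrac12\lambda_w(Z(\nu x))\qquad(\nu\in Y).\tag{3.2}$$

*Step 3: ramification at $\mathfrak q$.* Write $\varpi=\varpi_{\mathfrak q}$ and let $d\in O_{F,\mathfrak q}^\times$. By (3.1),
$$a(\varpi^3d^2,g)=a(\varpi^3,g)+2t\delta(d)a(\varpi^2).$$
Apply (1.1) to $f+\epsilon g$ at the idele $\varpi$, for elements $w_1,w_d$ above the uniformizers $\varpi,\varpi d$. Divide the second identity by the same unit $a(\varpi^2)$ as the first and subtract. This yields $b(w_d)-b(w_1)=2t\delta(d)$.

Since $\ell\nmid|\mathbb F_{\mathfrak q}|+1$, formula (2.3) now shows that, on the units at any $\mathfrak Q'\mid\mathfrak q$,
$$\lambda_w=t\,\psi(ww_{\mathfrak Q'}^{-1})\,\delta_{\mathfrak Q'} .$$
Multiply $\Phi_\phi$, and hence $t$, by the class number of $H$. As $\lambda_w$ is trivial on $H^\times$, (3.2) becomes
$$a(\nu y,g)=-\tfrac12\psi(ww_{\mathfrak Q}^{-1})\sum_{\sigma\in G}\phi(\sigma)^{-1}\delta_{\sigma\mathfrak Q}\big(u(Z(\nu x))^t\big).$$

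*Step 4: summation.* Scale the maps so that $t$ is the same positive integer for all $\phi$, and put
$$\Phi=\sum_{\phi\text{ odd}}\psi(ww_{\mathfrak Q}^{-1})^{-1}\,\Phi_\phi(\cdot)_y .$$
By (2.2), orthogonality and $u^c=u^{-1}$, this map has the required properties with $t|G|/2$ in place of $t$. ∎

### 3.2. Proof of the theorem

**Lemma 3.3.** *Let $F'=F(\mu_{\ell^N})$ with $N\ge0$. Let $M/HF'$ be a finite abelian $\ell$-extension with group $A$, Galois over $F'$. Consider the Frobenius elements in $A$ above the primes of $F$ that are inert in $L$, split completely in $F'$, and avoid a given finite set. They generate a subgroup containing the odd part $A^-$.*

*Proof.* Since $H$ is unramified at $\ell$, we have $\mathrm{Gal}(HF'/F')=\mathrm{Gal}(H/F)$. Any $s\notin G$ in this group lifts to an involution of $M$. Let $a\in A^-$. By Chebotarev's theorem for degree one primes of $F'$, the element $(as)^2=a\cdot sas^{-1}$ is one of the given Frobenius elements. The product of the elements obtained from $s$ and $sc$ is $a^2$. ∎

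*Proof of Theorem 3.1.* **(1) implies (2).** Fix $x$ and $Y$. By scaling, assume that $t$ in Proposition 3.2 is a power $\ell^N$ with $N\geq n$, and apply the proposition with $R=\mathcal O/t$. Then $\Phi$ kills $\mathrm{St}$, so $\Phi(e_1)\in S(\mathfrak c,R)$. Thus, for $\delta$ with values in $\mathbb Z/t$, the generating series of the class character
$$\lambda_{\mathfrak Q}:Z\mapsto\delta_{\mathfrak Q}(u(Z)^t)\bmod t$$
agrees on $Y$ with a form of level one. Applying a linear retraction $R\to\mathbb Z/t$, we may take this form over $\mathbb Z/t$.

The map $Z\mapsto u(Z)^t$ embeds $(\mathrm{Cl}(H)\otimes\mathbb Z_\ell)^-$ into $H^\times/t$, which embeds into $H(\mu_t)^\times/t$. The corresponding Kummer extension has group
$$A=A^-=\mathrm{Hom}\big((\mathrm{Cl}(H)\otimes\mathbb Z_\ell)^-,\mu_t\big).$$
Its Frobenius elements at inert primes are the characters $\lambda_{\mathfrak Q}$. By Lemma 3.3, $\lambda$ is a sum of such characters.

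So for every finite $Y$, the series of $\lambda$ agrees on $Y$ with an element of $\varinjlim_m S(\mathfrak c,\mathbb Z/\ell^m)$. This module is Artinian, so the element is unique for large $Y$. It is therefore independent of $Y$ and killed by $\ell^n$. This proves (2).

**(2) implies (1).** The product of the characters $\psi$, over all odd $\phi$, is a surjection $\Psi:C_L\to\tilde G$ onto a finite group, and $z\mapsto\Psi(z/z^*)$ embeds $G$ in $\tilde G$. Let $\mathfrak f$ be its conductor, chosen prime to $\ell$. We use §2 with $\psi=\Psi$, the ring $R=(\mathcal O/\ell^n)[\tilde G]/(1+c)$, and the tautological character $\phi$.

Put $\tilde\lambda(\mathfrak L)=\sum_\sigma\phi(\sigma)\lambda(\sigma\mathfrak L)$ and fix $w\notin C_L$. By Lemma 2.1, the element $b_{\mathfrak l}=\tilde\lambda(\mathfrak L)/\psi(ww_{\mathfrak L}^{-1})$ depends only on $\mathfrak l$. By (2), (2.1), Lemma 2.2 and (F1), the function $a+\epsilon B$ is the coefficient function of a form $\tilde f$ of type $\vartheta$.

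For $\mathfrak l\nmid\ell\mathfrak f$ put $h=(\langle\varpi_{\mathfrak l}\rangle-\det\rho(\varpi_{\mathfrak l}))\tilde f$. Comparing the recursion of Lemma 2.2 with (F1) shows that both $h$ and $\mathrm{diag}(\varpi_{\mathfrak l}^{-1},1)h$ are spherical at $\mathfrak l$. So $h$ is fixed by $\mathrm{SL}_2(F_{\mathfrak l})$, and invariance under the unipotent subgroup forces $h=0$. Thus $\tilde f$ has central character $\det\rho$ and is an eigenform.

By (F4) and (2.3), $\tilde\lambda$ agrees outside $\mathfrak f$ with an idele class character unramified outside $\mathfrak f$. Taking a coefficient in the group ring, the same holds for $\lambda$. Now repeat the argument with a conductor prime to $\mathfrak f$. The two odd characters coincide by Lemma 3.3. They are therefore unramified everywhere and agree with $\lambda$ at every inert prime. ∎

## 4. The divisor of a pair of RM points

We return to the setting of the introduction, with $L=K_1K_2$ and $F=\mathbb Q(\sqrt D)$. The norms $\mathrm{Nm}_i$ from $L$ to $K_i$ satisfy
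$$\mathrm{Nm}_1z\cdot\mathrm{Nm}_2z=\mathrm N_{L/\mathbb Q}z\cdot z/z^*,\tag{4.1}$$
for elements and for ideals. They induce a map $G\to\mathrm{Cl}^+(K_1)\times\mathrm{Cl}^+(K_2)$. It is injective by (4.1) and Lemma 2.1. It is surjective because the narrow Hilbert class fields have coprime discriminants. So the two meanings of $H$ agree.

### 4.1. The lattice of a pair

After translating by $\mathrm{SL}_2(\mathbb Z)$, assume $\tau>\tau'$ and $\omega>\omega'$. Let $\varepsilon_\tau,\varepsilon_\omega>1$ generate the totally positive units of $K_1,K_2$, and let $\gamma_\tau,\gamma_\omega$ be the automorphs. Put $I_\tau=\mathbb Z+\mathbb Z\tau$. We identify $\mathrm M_2(\mathbb Q)$ with $L$ by
$$v\longmapsto\det\left(\tbinom\tau1,\ v\tbinom\omega1\right).$$
Then $\mathrm M_2(\mathbb Z)$ becomes $\Lambda=I_\tau I_\omega$. The matrices $\gamma_\tau v$ and $v\gamma_\omega$ become $\varepsilon_\tau^{-1}v$ and $\varepsilon_\omega v$. The Plücker relation gives
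$$\det v=\mathrm{Tr}_{F/\mathbb Q}\,Q(v),\qquad Q(v)=\frac{vv^*}{(\tau-\tau')(\omega-\omega')}.$$
Write $v\langle\omega\rangle$ for the Möbius action and $\Delta_\tau$ for the geodesic from $\tau'$ to $\tau$. For $\det v>0$ put $o(v)=\Delta_\tau\cap\Delta_{v\langle\omega\rangle}$. Let $U$ be the group of units of $L$ with $\mathrm{Nm}=1$.

**Lemma 4.1.** *We have $U=\langle-1,\varepsilon_\tau,\varepsilon_\omega\rangle$. There is an element $x_0=x_0(\tau,\omega)\in\mathcal W$ of degree $\mathfrak d$ such that $[v\Lambda^{-1}]=Q(v)x_0$ whenever $o(v)=1$. It satisfies*
$$r(\nu x_0)=\sum_{v\in\Lambda/U,\ Q(v)=\nu}o(v),\qquad x_0(\omega,\tau)=c\,x_0(\tau,\omega).$$
*Multiplying the narrow classes of $I_\tau,I_\omega$ by $\mathrm{Nm}_1\mathfrak b^{-1},\mathrm{Nm}_2\mathfrak b^{-1}$ multiplies $x_0$ by the class of $\mathfrak b$ in $G$.*

*Proof.* By (4.1), an element of norm one is a product $a_1a_2$ with $a_i\in K_i^\times$. If the product is a unit, coprimality of the discriminants shows that $(a_1)$ comes from $\mathbb Q$. So we may take both $a_i$ to be units. Their norms are equal, hence both are $1$. This determines $U$.

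The quotient $Q(v)/Q(v)'$ is minus the cross-ratio of the endpoints of the two geodesics. So $o(v)\neq0$ exactly when $Q(v)\gg0$. The number $\mathrm{Nm}_1v$ has the sign of
$$(\tau-v\langle\omega\rangle)(\tau-v\langle\omega'\rangle)/(v\langle\omega\rangle-v\langle\omega'\rangle),$$
which records the side of $\Delta_{v\langle\omega\rangle}$ on which $\tau$ lies. Thus, for $Q(v)\gg0$, the number $o(v)$ is the sign of $\mathrm{Nm}_1v$, up to one universal sign. In particular $o(zv)=\operatorname{sgn}(z)o(v)$.

Lemma 2.1 now gives the existence of $x_0$ and the formula for $r$. The degree is $\mathfrak d$ because $\tau-\tau'=\mathrm N(I_\tau)\sqrt{D_1}$. Exchanging $\tau$ and $\omega$ preserves $\Lambda$ and $Q$ and reverses $o$. The last assertion follows from (4.1). ∎

Write $\mathrm{res}$ for the diagonal restriction $\mathbf q^\nu\mapsto\mathbf q^{\mathrm{Tr}\,\nu}$. Since $\Gamma_{\mathfrak d}=\mathrm{SL}_2(O_F)$ and $S_2(\mathrm{SL}_2(\mathbb Z))=0$,
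$$\mathrm{res}\,\theta_x=0\qquad\text{if }\deg x=\mathfrak d\text{ or }\mathfrak d/p .\tag{4.2}$$

The prime $p$ splits in $F$ into primes that are inert in $L$. Let $\mathfrak P\mid\mathfrak p$ be the prime of $H$ given by the embedding into $\mathbb C_p$. For $\mathrm T=\sum m_n\mathrm T_n$ define
$$Z_n=\sum_{\nu\gg0,\ \mathrm{Tr}\,\nu=n}Z(\nu x_0[\mathfrak P]^{-1}),\qquad Z_{\mathrm T}=\sum m_nZ_n,\qquad u_{\mathrm T}=u(Z_{\mathrm T}).$$
Lemma 4.1 and (2.1) give the *reciprocity law*: the Artin symbol of $\mathfrak b$ maps $u_{\mathrm T}(I_\tau,I_\omega)$ to $u_{\mathrm T}(\mathrm{Nm}_1\mathfrak b^{-1}I_\tau,\mathrm{Nm}_2\mathfrak b^{-1}I_\omega)$.

Every $\mathrm T\in\mathcal I_p$ kills $H^2(\Gamma,\mathbb Q)\simeq H^1(\Gamma_0(p),\mathbb Q)$ [Sp, §3.2]. Hence the functional $\sum m_na_n$ vanishes on $M_2(\Gamma_0(p))$.

### 4.2. Integrality and residues

For a prime $q\neq p$ inert in $K_1$ and $K_2$, and $\mathfrak Q\mid q$, put
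$$\Theta_{\mathfrak Q}=\mathrm{res}\,\theta_{x_0[\mathfrak P]^{-1}[\mathfrak Q]^{-1}}\in S_2(\Gamma_0(pq),\mathbb Z).$$

**Theorem 4.2.** *Let $\mathrm T=\sum m_n\mathrm T_n$ annihilate $S_2(\Gamma_0(p))$.*

*(1) We have $u_{\mathrm T}\in H^\times\otimes\mathbb Z[1/6pD]$.*

*(2) There is an integer $t\geq1$ such that the following holds for almost all $\mathfrak Q$ as above, all $\ell^N\mid q-1$ with $\ell\nmid6pD$, and all $\delta:\mathbb F_q^\times\to R=\mathcal O/\ell^N$. There is an $\mathrm{SL}_2(\mathbb F_q)$-equivariant map $\Phi:\mathcal E_\delta\to S_2(\Gamma_0(p)\cap\Gamma(q),R)$ with $\Phi(e_0)=t\Theta_{\mathfrak Q}$, and every such map satisfies*
$$t\,\delta_{\mathfrak Q}(u_{\mathrm T})=-\sum_nm_n\,a_n(\Phi(e_1)).$$

The form $\Phi(e_1)$ is the tame derivative of Theorem C.

*Proof.* Put $x=x_0[\mathfrak P]^{-1}$ and $\mathfrak c=\mathfrak d/\mathfrak p$, so that $\Gamma_0(p)\subset\Gamma_{\mathfrak c}$. For $\ell\nmid6pD$, diagonal restriction comes from a morphism of moduli stacks over $\mathbb Z_\ell$. It maps $S(\mathfrak c,R)$ to $S_2(\Gamma_0(p),R)=S_2(\Gamma_0(p),\mathbb Z)\otimes R$, on which $\sum m_na_n$ vanishes.

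By Theorem 3.1, every odd character of $\mathrm{Cl}(H)\otimes\mathbb Z_\ell$ therefore kills $Z_{\mathrm T}$. So $mZ_{\mathrm T}=(z)$ for some $m$ dividing a power of $6pD$, and $u_{\mathrm T}=(z/z^c)^{1/2m}$. This proves (1).

For (2), apply Proposition 3.2 to the set of $\nu$ that occur in $Z_{\mathrm T}$, and restrict to the diagonal. Two choices of $\Phi$ differ at $e_1$ by a cusp form of level $\Gamma_0(p)$, which does not change the sum. ∎

**Proposition 4.3.** *There are $\mathrm T\in\mathcal I_p$ and an inert prime $\mathfrak Q\mid\mathfrak q$ such that the part of $Z_{\mathrm T}$ above $\mathfrak q$ is a non-zero multiple of $\mathfrak Q-c\mathfrak Q$.*

*Proof.* Keep $x$ and $\mathfrak c$ as above, and fix a prime $p_0\nmid pD$. The ideal $\mathcal I_p$ contains a non-zero multiple of a product of annihilators of finitely generated abelian groups [Sp, §3.2]. So it contains a non-zero polynomial $P(\mathrm T_{p_0})$, say of degree $k$.

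By Hecke's equidistribution theorem there is $\nu\gg0$ such that $\mathfrak q=\nu\mathfrak c$ is prime, $\nu\equiv1/\sqrt D\bmod p_0^k$, and $\frac12<\nu/\nu'<2$. Since $\chi(\mathfrak c)=-1$, the prime $\mathfrak q$ is inert, and $Z(\nu x)=\mathfrak Q-c\mathfrak Q$ where $[\mathfrak Q]=\nu x$.

Any other index contributing above $\mathfrak q$ is $\nu\mu$, for a totally positive integer $\mu\neq1$ of $F$. Then $\mathrm{Tr}\,\mu\geq3$, so $\mathrm{Tr}(\nu\mu)>\mathrm{Tr}\,\nu$. Write $\mathrm{Tr}\,\nu=p_0^kn$ and take $\mathrm T=P(\mathrm T_{p_0})\mathrm T_n$. ∎

## 5. Evaluations and the conjecture of Darmon–Vonk

**Theorem 5.1.** *For $\mathrm T\in\mathcal I_p$ we have $J_p^{\mathrm T}(\tau,\omega)=u_{\mathrm T}$ in the $\mathbb Q$-vector space $\mathbb C_p^\times/E_\tau E_\omega$.*

We treat all embeddings of $L$ at once. Write $pO_F=\mathfrak p_1\mathfrak p_2$, choose primes $\mathfrak P_i\mid\mathfrak p_i$ of $H$, and put $L_p=L\otimes\mathbb Q_p=H_{\mathfrak P_1}\times H_{\mathfrak P_2}$. Let $\mathbf u_n\in L_p^\times\otimes\mathbb Q$ have as $i$-th component the element $u(Z_n)$ formed with $\mathfrak P_i$. Throughout, $\eta:L_p^\times\to\mathbb Z_p$ denotes a continuous homomorphism with $\eta(\varepsilon_\omega)=0$.

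### 5.1. A limit formula

Let $\varphi$ be a function on $\Lambda\setminus\{0\}$ that is invariant under $\pm\varepsilon_\omega^{\mathbb Z}$. For cusps $s_1,s_2$ put
$$P_{s_1,s_2}(\varphi)=\sum_{v\in\Lambda/\pm\varepsilon_\omega^{\mathbb Z},\ \det v>0}\big((s_1,s_2)\cap\Delta_{v\langle\omega\rangle}\big)\,\varphi(v)\,\mathbf q^{\det v},\qquad P=P_{\infty,\gamma_\tau\infty}.$$
Each coefficient is a finite sum.

**Lemma 5.2.** *Let $q$ be a prime.*

*(1) If $\varphi$ is $U$-invariant, then $P(\varphi)=\sum_{v\in\Lambda/U,\ \det v>0}o(v)\varphi(v)\mathbf q^{\det v}$.*

*(2) If $\varphi$ is integer-valued and factors through $\Lambda/q\Lambda$, then $P_{s_1,s_2}(\varphi)$ is, up to its constant term, a weight two form of $q$-power level.*

*(3) Let $\zeta\in L$ satisfy $\zeta\zeta^*=1$ and $\operatorname{sgn}\zeta=-1$. Let $\Lambda'$ and $\zeta\Lambda'$ be ideals between $q\Lambda$ and $\Lambda$. Then $P(\eta1_{\Lambda'})+P(\eta1_{\zeta\Lambda'})$ is a $\mathbb Z_p$-linear combination of series as in (2).*

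*Proof.* (1) The $\gamma_\tau$-translates of $(\infty,\gamma_\tau\infty)$ form a path from $\tau'$ to $\tau$.

(2) By Manin's trick we may assume $(s_1,s_2)=(0,\infty)$. Write $v\binom\omega1=\binom{a_1}{a_2}$ with $a_i\in I_\omega$, and put $\mu=a_1a_2'/(\omega-\omega')\in K_2$. Then $\det v=\mathrm{Tr}\,\mu$. The intersection number is non-zero exactly when $\mu\gg0$, and then it is the sign of $a_2a_2'$, up to a universal sign. So our series is the non-constant part of the diagonal restriction of one of Hecke's weight one Eisenstein series over $K_2$ [He], of $q$-power level.

(3) By (4.1), multiplication by $\zeta$ is a map $v\mapsto g_1vg_2$. Here $g_1$ and $g_2$ fix $\tau$ and $\omega$ respectively and have negative determinants with product $1$. Thus $g_1$ reverses intersection numbers and commutes with $\gamma_\tau$. With $s=g_1^{-1}\infty$,
$$P(\eta1_{\zeta\Lambda'})=-P_{s,\gamma_\tau s}\big((\eta+\eta(\zeta))1_{\Lambda'}\big).$$
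Finally, additivity in the path gives
$$P_{s,\gamma_\tau s}(\eta1_{\Lambda'})-P(\eta1_{\Lambda'})=-\eta(\varepsilon_\tau)P_{\infty,s}(1_{\Lambda'}).\qquad∎$$

**Lemma 5.3.** *Let $\mathrm T=\sum m_n\mathrm T_n\in\mathcal I_p$. There is $\mathbf J\in L_p^\times\otimes\mathbb Q$ whose image under each embedding $L\to\mathbb C_p$ is, modulo $E_\tau$, the number $J_p^{\mathrm T}(\tau,\omega)$ formed with that embedding. It satisfies*
$$\eta(\mathbf J)=\lim_{k\to\infty}\sum_nm_n\,a_{np^{2k}}(P(\eta)).$$
*Moreover $Z_{np^2}=Z_n$ for all $n$.*

*Proof.* We recall the product of [DV]. The class $\mathrm T_n\mathcal D_\omega$ is represented by the modular symbol that is the limit in $k$ of
$$\sum_{v\in\Lambda/\pm\varepsilon_\omega^{\mathbb Z},\ \det v=np^{2k}}\big((s_1,s_2)\cap\Delta_{v\langle\omega\rangle}\big)\cdot v\langle\omega\rangle .\tag{5.1}$$
Each point reduces to a vertex of the Bruhat–Tits tree, and (5.1) is the part of the limit above a finite set of vertices. The part above one vertex has degree zero, since a conjugate of $\mathrm{SL}_2(\mathbb Z)$ has no non-zero invariant $\mathbb Z$-valued modular symbol. The corresponding rational functions therefore converge modulo scalars. Combining them with exponents $m_n$ gives a class $\bar J\in H^1(\Gamma,\mathcal M^\times/\mathbb C_p^\times)$, where $\mathcal M$ is the field of rigid meromorphic functions.

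Taking differences of Gauss valuations at adjacent vertices maps this group to $H^1(\Gamma_0(p),\mathbb Q)$. The map kills $\bar J$ by the degree zero property. It kills $\mathcal J^{\mathrm T}_\omega$ because on $H^1(\Gamma,\mathcal M^\times)$ it factors through $H^1(\mathrm{SL}_2(\mathbb Z),\mathbb Q)^2=0$. By [Sp, §4.1 and §6.1], the analytic theta cocycle $\mathcal J_\omega^{\mathrm T}/\bar J$ is a rational power of the trivial cocycle, whose value lies in $E_\tau$.

As $H_1(\mathrm{SL}_2(\mathbb Z),\mathbb Q)=0$, the cycle $\gamma_\tau\otimes\tau$ is rationally homologous to a cycle with coefficients in degree zero divisors on $\mathrm{SL}_2(\mathbb Z)\tau$. Let $\mathbf J$ be the pairing of this cycle with $\bar J$.

Apply $\eta$ to the rational function with divisor (5.1), restricted to the orbit of $\tau$. Modulo constants, the result is represented by
$$z\mapsto\sum_v\big((s_1,s_2)\cap\Delta_{v\langle\omega\rangle}\big)\,\eta\left(\det\left(\tbinom z1,v\tbinom\omega1\right)\right).$$
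This is an $\mathrm{SL}_2(\mathbb Z)$-invariant modular symbol, because the degree is zero and $\eta(\varepsilon_\omega)=0$. Its value on $\gamma_\tau\otimes\tau$ is $a_{np^{2k}}(P(\eta))$. The limit formula follows.

For the last assertion take $\mathfrak p=\mathfrak p_1$ and put $k_i=\operatorname{ord}_{\mathfrak p_i}\nu$. Multiplication by $p^2$ does not change $r$ on elements of integral degree. At primes not above $p$, only indices with $k_1$ odd and $k_2$ even contribute. For these, $p^2\mid\mathrm{Tr}\,\nu$ forces $p^2\mid\nu$.

Above $\mathfrak p_1$ and $\mathfrak p_2$ the multiplicities have the forms
$$\sum_\nu\tfrac{k_1}2\,r(\nu x')\qquad\text{and}\qquad\sum_\nu\tfrac{k_2+1}2\,r(\nu x''),$$
with $\deg x'=\mathfrak d$ and $\deg x''=\mathfrak d/p$. By (4.2) we may add any constant to the weights. Use the weights $k_1/2$ and $(k_2-1)/2$. Then the terms of trace $np^2$ with non-zero weight come exactly from the terms of trace $n$, with the weight raised by one. ∎

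### 5.2. A $p$-adic generating series

**Proposition 5.4.** *Up to a constant term, the series $P(\eta)-\sum_{n\geq1}\eta(\mathbf u_n)\mathbf q^n$ is a $p$-adic modular form of weight two and level one.*

We first state the input from Hida theory. Take $\ell=p$ in the definition of $\mathcal O$, and choose the characters $\psi$ unramified at $p$. Let $q\equiv1\bmod p$ be a prime, unramified for all $\psi$, with Frobenius $c$ in $\mathrm{Gal}(H/\mathbb Q)$. At each of the four primes $\mathfrak v\mid pq$ of $F$, the Frobenius eigenvalues of $\rho$ are opposite. Choose one of them, $\alpha_{\mathfrak v}$. There are sixteen choices $\alpha$, and we write $\alpha_i=\alpha_{\mathfrak p_i}$.

The nearly ordinary Hecke algebra $\mathbb T$ with fixed central character, localized at the corresponding stabilization of $f$, has the following properties. See [Hi1, Hi2, Wi], and [SW, §3] for the auxiliary level.

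* **(H1)** It is topologically generated by the traces of a representation $\rho_{\mathbb T}$ of determinant $\det\rho$. An augmentation $\pi:\mathbb T\to\mathcal O$ specializes $\rho_{\mathbb T}$ to $\rho$. Inertia outside $pq$ acts as in $\rho$.
* **(H2)** For $\mathfrak v\mid pq$, the local representation has a quotient character $\chi_{\mathfrak v}$ of $F_{\mathfrak v}^\times$, which specializes to the unramified character $\alpha_{\mathfrak v}$. It is a direct summand if $\mathfrak v\mid q$.
* **(H3)** These characters make $\mathbb T$ an algebra over the completed group ring $\mathbf\Lambda$ of the pro-$p$ quotient of $\prod_{\mathfrak v\mid pq}O_{\mathfrak v}^\times$. There is a faithful $\mathbb T$-module $\mathbf M$ that is finite free over $\mathbf\Lambda$.
* **(H4)** Let $\mathbf a(y)$, for integral $y$, be the product of the $\chi_{\mathfrak v}(y_{\mathfrak v})$ with the solution of the Hecke recursions outside $pq$. The ring $\mathbb T$ embeds in the product of its points with $\chi_{\mathfrak p_i}(d)=d^{t_i}$ on units, for positive integers $t_i$. Let $(y)=\mathfrak d$, with $y_{\mathfrak v}=1$ for $\mathfrak v\mid pq$. At such a point, $\mathbf F=\sum\mathbf a(\nu y)\mathbf q^\nu$ is a cusp form of weight $(1+2t_1,1+2t_2)$ on $\Gamma_0(p)\cap\Gamma_1(q)$.

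*Proof of Proposition 5.4.* If $\eta$ is the valuation at $\mathfrak P_i$, the series is zero by Lemmas 4.1 and 5.2(1) and the definition of $Z$. So assume that $\eta$ kills the uniformizers $\varpi_i=p\in F_{\mathfrak p_i}$.

Put $R=\mathcal O/p^N$. We shall multiply $\eta$, and all data linear in it, finitely often by constants independent of $N$ and $q$, without changing notation.

*Step 1: derivations.* A continuous $\mathcal O$-derivation $\partial:\mathbb T\to R$ at $\pi$ gives a deformation $\tilde\rho$ as in §2.3. Write $\alpha_{\mathfrak v}(1+\epsilon\mu_{\mathfrak v})$ for the image of $\chi_{\mathfrak v}$. Let $\xi=\kappa_{11}$, an additive character of $C_L$ with $\xi(z^*)=-\xi(z)$.

By (H1) and (H2), $\lambda_w$ is unramified outside $p$ and $\xi$ is unramified outside $pq$. For $\mathfrak v\mid q$ we have $\xi=\mu_{\mathfrak v}$ at the prime $\mathfrak V\mid\mathfrak v$ of $L$ with $\psi(\mathfrak V)=\alpha_{\mathfrak v}$.

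At $\mathfrak P'\mid\mathfrak p_i$, rescale the basis so that $\rho(w_{\mathfrak P'})=\alpha_i\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Then (H2) gives $(1,1)\kappa(z)=\mu_{\mathfrak p_i}(\mathrm{Nm}\,z)(1,1)$ for $z\in H_{\mathfrak P'}^\times=L_{\mathfrak p_i}^\times$. Hence
$$\lambda_w(z)=\alpha_i\,\psi(ww_{\mathfrak P'}^{-1})\big(\mu_{\mathfrak p_i}(\mathrm{Nm}\,z)-\xi(z)\big).\tag{5.2}$$

The groups $U$ and $O_{F,p}^\times$ topologically generate a subgroup of finite index in $O_{L,p}^\times$. Indeed, $\log\varepsilon_\tau$ and $\log\varepsilon_\omega$ are non-zero $\mathbb Q_p$-multiples of $\sqrt{D_1}$ and $\sqrt{D_2}$.

Suppose that $\partial$ kills $\mathbf\Lambda$. Then $\xi$ is unramified outside $p$, and its component at $p$ kills these two groups. So a constant kills $\xi$. By (5.2) a constant then kills $\lambda_w$, and hence the class of $\kappa$. This class is also unramified at $q$. Therefore, if $\wp$ is the augmentation ideal of $\mathbb T_0=\mathbb T\otimes_{\mathbf\Lambda}\mathcal O$, the length of $\wp/\wp^2$ is bounded independently of $q$.

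We deduce that *a constant multiple of any derivation $\mathbf\Lambda\to R$ extends to $\mathbb T$*. The Fitting ideal of $\wp$ annihilates $\wp$ and contains an element $e$ such that $\pi(e)$ is a constant. By (H3), the free $\mathcal O$-module $\mathbf M_0=\mathbf M\otimes_{\mathbf\Lambda}\mathcal O$ has a primitive vector $m$ killed by $\wp$. Choose a linear form $m^\vee$ with $m^\vee(m)=1$.

The given derivation defines a map $\mathbf\Lambda\to R[\epsilon]$. Lift $m$ to $\tilde m\in\mathbf M\otimes_{\mathbf\Lambda}R[\epsilon]$, and write $(X-\pi(X))\tilde m=\epsilon m_X$ for $X\in\mathbb T$. Then $X\mapsto m^\vee(e\,m_X)$ is a derivation, and it extends $\pi(e)$ times the given one.

*Step 2: choice of the derivation.* The field $H$ is unramified at $p$, and $\varepsilon_\tau$ is not a $p$-th power in the abelian extension $H(\mu_{p^N})$ of $L$. So there are infinitely many $q\equiv1\bmod p^N$ with Frobenius $c$ such that $\varepsilon_\tau$ is not a $p$-th power modulo a prime of $K_1$ above $q$.

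Compose $z\mapsto\mathrm{Nm}_1(z/z^*)$ with a suitable multiple of a discrete logarithm at that prime. This gives $\delta:(O_L/q)^\times\to R$ with $\delta(z^*)=-\delta(z)$ and $\delta=\eta$ on $U$.

By Step 1 we may choose $\partial$ so that $\xi=\delta$ on the units above $q$, and $\mu_{\mathfrak p_i}=\eta/2$ on $O_{\mathfrak p_i}^\times$. Since $\xi$ kills $U$, we get
$$\mu_{\mathfrak p_i}\circ\mathrm{Nm}-\xi=\eta\quad\text{on the units above }p .\tag{5.3}$$
Indeed, the identity on $O_{L,p}^\times$ holds on $U$ and on $O_{F,p}^\times$, hence everywhere after scaling. After scaling by the class number of $L$, the character $\xi$ is the same for all $\phi$ and $\alpha$.

By (5.2) and reciprocity, odd divisors satisfy $\lambda_w(Z)=\alpha_1\lambda_w^{(1)}(Z)+\alpha_2\lambda_w^{(2)}(Z)$, where
$$\lambda_w^{(i)}(Z)=-\sum_{\mathfrak P'\mid\mathfrak p_i}\psi(ww_{\mathfrak P'}^{-1})\,\eta(u(Z)_{\mathfrak P'}).\tag{5.4}$$
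Accordingly $b_{\mathfrak l}:=b(w_{\mathfrak L})=\alpha_1b^{(1)}_{\mathfrak l}+\alpha_2b_{\mathfrak l}^{(2)}$, with $b^{(i)}_{\mathfrak l}$ independent of $\alpha$. We also have $b_{\mathfrak p_i}=2\alpha_i\mu_{\mathfrak p_i}(\varpi_i)$.

*Step 3: Fourier coefficients.* Write $x_0=(w_0,y)$ with $y$ as in (H4), and put
$$\mathcal G=\frac2{|G|}\sum_{\phi\text{ odd}}\psi(w_0)^{-1}\cdot\frac1{16}\sum_\alpha\partial\mathbf F .$$
The denominator $|G|$ is absorbed by scaling. By the Leibniz rule, $\partial\mathbf a(y')$ is a sum of two parts.

The first part comes from the split primes and from the unit parts of $y'$ at $p$. By (5.3), its average over $\alpha_1,\alpha_2$ is
$$\sum_z\psi(z)\big(\xi(z)+\eta(z_p)\big).$$
Here $z$ runs over the integral ideles of norm $y'$ with component $1$ at the two primes $\mathfrak V^*$ above $q$, modulo norm one units outside $q$.

For $y'=\nu y$, summation over $\phi$ retains the ideals $v\Lambda^{-1}$ with $Q(v)=\nu$, each with sign $o(v)$. The corresponding idele is the product of $v$, a fixed idele, and a unit at $q$ whose residue depends only on $v\bmod q\Lambda$. As $\xi$ kills $L^\times$, this part contributes
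$$P\big(\varphi_\alpha\cdot(\eta+\eta')\big)$$
to the diagonal restriction, by Lemma 5.2(1). Here $\eta'$ factors through $\Lambda/q\Lambda$, and $\varphi_\alpha=\prod_{\mathfrak v\mid q}(1-1_{\mathfrak V^*\Lambda})$. The function $\varphi_\alpha(\eta+\eta')$ is $U$-invariant, so $\varphi_\alpha\eta'$ is invariant under $\pm\varepsilon_\omega^{\mathbb Z}$.

Each $\mathfrak V$ has class $c$ in $G$. So $\mathfrak V/\mathfrak V^*=(\zeta)$ with $\zeta\zeta^*=1$ and $\operatorname{sgn}\zeta=-1$. Expand $\varphi_\alpha$ and average over the four choices at $q$. By Lemma 5.2(3), all terms except $P(\eta)$ cancel in pairs, modulo $R$-linear combinations of series as in Lemma 5.2(2).

The second part comes from the $b_{\mathfrak l}$. With $a_\alpha=\pi\circ\mathbf a$, it equals
$$\sum_{\mathfrak l\text{ inert}}\frac{1+\operatorname{ord}_{\mathfrak l}y'}2\,b_{\mathfrak l}\,a_\alpha(y'/\varpi_{\mathfrak l})-\frac12\sum_ib_{\mathfrak p_i}\,a_\alpha(y'/\varpi_i).$$
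The average of $\alpha_ia_\alpha(y')$ over $\alpha$ is $\alpha_i^2a(y'/\varpi_i)$. So the average of this part is
$$\sum_i\alpha_i^2B^{(i)}(y'/\varpi_i)+C\,a(y'/\varpi_1\varpi_2),$$
where $C\in R$ and $B^{(i)}$ is formed from $b^{(i)}$ as in Lemma 2.2. The last term has zero diagonal restriction by (4.2).

Since $\alpha_i^2=\psi(w_{\mathfrak P_i}^2)$, Lemma 2.2 and (5.4) give
$$\alpha_i^2B^{(i)}(\nu y/\varpi_i)=-\frac{\psi(w_0)}2\sum_{\sigma\in G}\phi(\sigma)^{-1}\eta\Big(u\big(Z(\nu x_0[\mathfrak P_i]^{-1})\big)_{\sigma\mathfrak P_i}\Big).$$
Summing over $\phi$ and $i$, we conclude that
$$\mathrm{res}\,\mathcal G\equiv P(\eta)-\sum_n\eta(\mathbf u_n)\mathbf q^n\tag{5.5}$$
modulo $R$-linear combinations of series as in Lemma 5.2(2).

*Step 4: weight and level.* Let $\mathbb V_q\subset R[[\mathbf q]]$ be the reduction of Katz's ring of divided congruences of $q$-power level [Ka]. It carries operators $\langle d\rangle$ for $d\in\mathbb Z_p^\times$, acting by $d^k$ in weight $k$.

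By (H4) and Chevalley's lemma, $\partial$ factors through the image of $\mathbb T$ in a finite product of classical points. It then lifts to a linear combination of these points. So $\mathrm{res}\,\partial\mathbf F\in\mathbb V_q$, and
$$(\langle d\rangle-d^2)\,\mathrm{res}\,\partial\mathbf F=d^2\eta(d)\,\mathrm{res}\,\pi(\mathbf F).$$
In the combination defining $\mathcal G$, the right sides add up to a multiple of $\mathrm{res}\,\theta_{x_0}=0$.

By Lemma 5.2(2), the right side $h$ of (5.5) therefore lies in $\mathbb V_q$, and $(\langle d\rangle-d^2)h$ is constant. But $h$ does not depend on $q$. Using two different primes $q$, we see that it has level one.

As $N$ is arbitrary and all scalings were independent of $N$, the same statements hold in characteristic zero. Adding a suitable constant to $h$ makes its weight two. ∎

### 5.3. Proof of the main theorem

*Proof of Theorem 5.1.* Apply the ordinary projector $\lim U_p^{k!}$ to the form of Proposition 5.4. By Hida's control theorem the result lies in $M_2(\Gamma_0(p))$, so it is killed by $\sum m_na_n$. Put $\mathbf u=\prod\mathbf u_n^{m_n}$. Lemma 5.3 now gives $\eta(\mathbf J)=\eta(\mathbf u)$ for every $\eta$ that kills $\varepsilon_\omega$. Hence $\mathbf J/\mathbf u$ has trivial valuations, and
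$$\log(\mathbf J/\mathbf u)=a\log\varepsilon_\omega\quad\text{in }L_p,\qquad a\in\mathbb Q_p .$$

Exchanging $\tau$ and $\omega$ inverts $\mathbf u$, by Lemma 4.1. So the element $\mathbf J'$ attached to $(\omega,\tau)$ satisfies $\log(\mathbf J'\mathbf u)=a'\log\varepsilon_\tau$ with $a'\in\mathbb Q_p$.

Sprehe's theorem [Sp, §6.3] states that $J_p^{\mathrm T}(\tau,\omega)J_p^{\mathrm T}(\omega,\tau)\in E_\tau E_\omega$. Apply it to two embeddings of $L$ that agree on $K_1$ and differ on $K_2$. Both numbers $\pm a\log\varepsilon_\omega+a'\log\varepsilon_\tau$ then lie in $\mathbb Q\log\varepsilon_\tau+\mathbb Q\log\varepsilon_\omega\subset\mathbb C_p$. So does $a\log\varepsilon_\omega$, and the theorem follows. ∎

**Corollary 5.5.** *There is $\mathrm T\in\mathcal I_p$ such that every $z\in H^\times$ representing a non-zero power of $J_p^{\mathrm T}(\tau,\omega)$ modulo $E_\tau E_\omega$ satisfies $H=K_1K_2(z)$.*

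*Proof.* Take $\mathrm T$ as in Proposition 4.3. By Theorem 5.1, the divisor of $z$ is a non-zero multiple of $Z_{\mathrm T}$. An element of $G$ that fixes $z$ therefore fixes $\mathfrak Q-c\mathfrak Q$, and hence $\mathfrak Q$. It is trivial because $\mathfrak qO_L$ splits completely in $H$. ∎

## References

[Be] A. Betina, *Les variétés de Hecke–Hilbert aux points classiques de poids 1*, arXiv:1606.08901.

[Br] C. Breuil, *Invariant $\mathcal L$ et série spéciale $p$-adique*, Ann. Sci. ÉNS 37 (2004).

[Ca] H. Carayol, *Sur les représentations $\ell$-adiques associées aux formes modulaires de Hilbert*, Ann. Sci. ÉNS 19 (1986).

[CG] F. Calegari, D. Geraghty, *Modularity lifting beyond the Taylor–Wiles method*, Invent. Math. 211 (2018).

[Da] M. Daas, *CM-values of $p$-adic $\Theta$-functions*, arXiv:2309.17251.

[DDW] S. Deo, M. Dimitrov, G. Wiese, *Unramifiedness of weight 1 Hilbert Hecke algebras*, Algebra Number Theory 18 (2024).

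[DHRV] H. Darmon, M. Harris, V. Rotger, A. Venkatesh, *The derived Hecke algebra for dihedral weight one forms*, Michigan Math. J. 72 (2022).

[Di] F. Diamond, *Compactifications of Iwahori-level Hilbert modular varieties*, arXiv:2211.06922.

[DJ] H. Damm-Johnsen, *On a theorem of Rickards*, arXiv:2510.26655.

[DK] S. Dasgupta, M. Kakde, *Brumer–Stark units and explicit class field theory*, Duke Math. J. 173 (2024).

[DLR] H. Darmon, A. Lauder, V. Rotger, *Overconvergent generalised eigenforms of weight one and class fields of real quadratic fields*, Adv. Math. 283 (2015).

[DPV] H. Darmon, A. Pozzi, J. Vonk, *The values of the Dedekind–Rademacher cocycle at real multiplication points*, arXiv:2103.02490.

[dS] E. de Shalit, *On the $p$-adic periods of $X_0(p)$*, Math. Ann. 303 (1995).

[DV] H. Darmon, J. Vonk, *Singular moduli for real quadratic fields: a rigid analytic approach*, Duke Math. J. 170 (2021).

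[ERX] M. Emerton, D. Reduzzi, L. Xiao, *Unramifiedness of Galois representations arising from Hilbert modular surfaces*, Forum Math. Sigma 5 (2017).

[FLPSW] P. Fust, J. Ludwig, A. Pozzi, M. Santos, H. Wiersema, *Real quadratic singular moduli and $p$-adic families of modular forms*, arXiv:2309.11974.

[GZ] B. Gross, D. Zagier, *On singular moduli*, J. reine angew. Math. 355 (1985).

[Ha] M. Harris, *Automorphic forms of $\bar\partial$-cohomology type as coherent cohomology classes*, J. Differential Geom. 32 (1990).

[He] E. Hecke, *Analytische Funktionen und algebraische Zahlen II*, Abh. Math. Sem. Hamburg 3 (1924).

[Hi1] H. Hida, *On nearly ordinary Hecke algebras for GL(2) over totally real fields*, Adv. Stud. Pure Math. 17 (1989).

[Hi2] H. Hida, *Nearly ordinary Hecke algebras and Galois representations of several variables*, in *Algebraic analysis, geometry, and number theory*, Johns Hopkins Univ. Press (1989).

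[HV] M. Harris, A. Venkatesh, *Derived Hecke algebra for weight one forms*, Exp. Math. 28 (2019).

[HY] B. Howard, T. Yang, *Singular moduli refined*, arXiv:1202.6410.

[Ka] N. Katz, *Higher congruences between modular forms*, Ann. of Math. 101 (1975).

[KRY] S. Kudla, M. Rapoport, T. Yang, *On the derivative of an Eisenstein series of weight one*, IMRN (1999).

[Ri] J. Rickards, *Counting intersection numbers of closed geodesics on Shimura curves*, arXiv:2104.01968.

[Sp] S. Sprehe, *Antisymmetry of real quadratic singular moduli*, arXiv:2603.09764.

[Su] J. Su, *Coherent cohomology of Shimura varieties and automorphic forms*, arXiv:1810.12056.

[SW] C. Skinner, A. Wiles, *Residually reducible representations and modular forms*, Publ. Math. IHÉS 89 (1999).

[Ta] R. Taylor, *On Galois representations associated to Hilbert modular forms*, Invent. Math. 98 (1989).

[Wi] A. Wiles, *On ordinary $\lambda$-adic representations associated to modular forms*, Invent. Math. 94 (1988).
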